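# Kotani's theorem and spectral measures of positive capacity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the spectral measures of an ergodic Jacobi matrix on $\mathbb Z$ are almost surely carried by a set of zero logarithmic capacity, unless its coefficients are deterministic. This extends Kotani's theorem from absolutely continuous spectrum to all spectrum of positive capacity, and in particular of positive Hausdorff dimension. We assume no mixing and no positivity of the Lyapunov exponent. We also show that, for every ergodic Jacobi matrix, the part of the spectral measure that vanishes on polar sets is determined by the coefficients on a half-line.

## Introduction

The subject of this note is the singular spectrum of ergodic Jacobi matrices whose coefficients cannot be predicted from their past. Section 1 prepares three estimates from potential theory and information theory. The main results are stated and proved in Section 2.

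A stationary sequence is called deterministic if its values on a left half-line determine the rest. Kotani [K] proved that a nondeterministic ergodic potential produces no absolutely continuous spectrum. The discrete versions are due to Simon [S1] and Minami [M]; see [D] for a survey. The proof rests on boundary uniqueness for analytic functions. It therefore needs the set $Z$ where the Lyapunov exponent $L$ vanishes to have positive Lebesgue measure.

Spectral measures can be quite continuous when $Z$ has measure zero. The Fibonacci Hamiltonian has spectrum of measure zero [Su], while its spectral measures have positive Hausdorff dimension [J-L], [D-K-L]. Can a nondeterministic operator have spectrum of this kind?

On $\{L>0\}$ the answer is known to be negative. Simon [S2] showed that there the spectral measures are carried by sets of zero capacity; for whole-line and block operators see Wang, Zhang and Zhou [W-Z-Z]. The question thus concerns $Z$. For independent potentials [C-K-M], and for many potentials generated by hyperbolic maps and measures with local product structure [A-D-Z], the set $Z$ is at most countable. For a general nondeterministic sequence we know of no earlier result that excludes spectral measures of positive dimension on $Z$.

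We answer the question in full generality. We will prove that *the spectral measures of every nondeterministic ergodic Jacobi matrix are almost surely carried by a set of zero logarithmic capacity.* In particular, this holds for every finitely valued ergodic potential of positive entropy.

The proof has two steps. First we show that the non-polar part of the spectral measure is a function of the past. Here we use a version, at complex energy, of Ledrappier's inequality between entropy and exponent [L1] (see also [L2]). Then we show that a non-zero covariant part of the spectral measure, if it is known from the past, predicts the coefficients. This step replaces boundary uniqueness. It combines the innovations of linear prediction theory with a mass transport count, and is an ergodic relative of the uniqueness theorems with mixed spectral data [G-S].

We do not prove that the spectrum is pure point. Singular continuous spectrum on sets of zero capacity is not excluded.

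## 1. Polar sets, Weyl functions and conditional measures

Fix $C>0$. Let $\Omega$ be the space of sequences $\omega=(\omega_n)_{n\in\mathbb Z}$ with $\omega_n=(a_n,b_n)\in(0,C]\times[-C,C]$. Let $\mathbb P$ be a probability measure on $\Omega$, invariant and ergodic under the shift $(T\omega)_n=\omega_{n+1}$. We assume throughout that
$$A=\mathbb E\log a_0>-\infty .$$
The operator $J=J_\omega$ acts in $\ell^2(\mathbb Z)$ by
$$(Ju)(n)=a_nu(n+1)+b_nu(n)+a_{n-1}u(n-1).$$
Schrödinger operators correspond to $a_n\equiv1$. Let $\mathcal F_n$ be the $\sigma$-algebra generated by $\omega_j$, $j<n$. Measurability is understood modulo null sets.

**Definition.** The measure $\mathbb P$ is *deterministic* if $\omega_0$ is $\mathcal F_0$-measurable.

By Rokhlin's theorem [R], $\mathbb P$ disintegrates into conditional measures $\mathbb P(\,\cdot\,|\mathcal F_0)$. A bar will denote averaging against them. We apply it both to random variables and to random measures.

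Let $\mu_f$ be the spectral measure of a vector $f$ for $J$, and let $\nu=\mathbb E\mu_{\delta_0}$ be the density of states. For an integer interval $\Lambda$, let $J_\Lambda$ be the compression of $J$ to $\ell^2(\Lambda)$. If $\Lambda$ is finite, put $D_\Lambda(z)=\det(z-J_\Lambda)$. The Weyl functions
$$m_n(z)=\langle (J_{[n,\infty)}-z)^{-1}\delta_n,\delta_n\rangle,\qquad z\in\mathbb C_+,$$
satisfy
$$1/m_n=b_n-z-a_n^2m_{n+1}.\tag{1}$$

We use the following standard facts [C-L]. Almost surely, the normalized zero counting measures of $D_{[1,n]}$, $D_{[-n,-1]}$ and $D_{[-n,n]}$ converge weakly to $\nu$. The Lyapunov exponent satisfies
$$L(z)=\int\log|z-x|\,d\nu(x)-A\ \ge0\quad(z\in\mathbb C),\qquad L(z)=-\mathbb E\log|a_0m_0(z)|\quad(z\in\mathbb C_+).\tag{2}$$
No lower bound on $a_n$ is needed here. The two expressions agree on $\mathbb C_+$, as one sees by factoring $D_{[0,n]}$ into truncated Weyl functions. Also, (1) gives $\operatorname{Im}m_0\ge|a_0m_0|^2\operatorname{Im}m_1$, whence $L\geq0$. We put $Z=\{E\in\mathbb R: L(E)=0\}$.

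For $z=E+i\eta\in\mathbb C_+$ and a finite positive measure $\lambda$ with compact support in $\mathbb R$, set
$$K_\eta(s)=\frac{\eta^2}{s^2+\eta^2},\qquad K\lambda(z)=\int K_\eta(x-E)\,d\lambda(x),$$
$$U\lambda(E)=\int_0^1K\lambda(E+i\eta)\,\frac{d\eta}\eta=\frac12\int\log\Big(1+\frac1{|x-E|^2}\Big)d\lambda(x).\tag{3}$$
We write $N=K\nu$. By (2),
$$N(E+i\eta)=\eta\,\frac{\partial}{\partial\eta}L(E+i\eta).\tag{4}$$

**Definition.** A Borel set $S\subset\mathbb R$ is *polar* if $\lambda(S)=0$ for every $\lambda$ of finite energy $\int U\lambda\,d\lambda$. Equivalently, $S$ has zero logarithmic capacity.

Polar sets have Hausdorff dimension zero, and $\{U\lambda=\infty\}$ is always polar [Ra]. The restriction of $\lambda$ to $\{U\lambda\le M\}$ has finite energy. Hence the restriction
$$\lambda^\circ=\lambda|_{\{U\lambda<\infty\}}$$
vanishes on polar sets, and it is the largest measure below $\lambda$ with this property. We call it the *non-polar part* of $\lambda$.

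Since $a_n>0$, the vectors $\delta_0,\delta_1$ form a cyclic pair. So every $\mu_f$ is absolutely continuous with respect to $\rho=\mu_{\delta_0}+\mu_{\delta_1}$. Put
$$Q^\circ=\mathbf 1_{\{U\rho<\infty\}}(J).\tag{5}$$
Then $\mu_{Q^\circ f}=\mu_f^\circ$ for every $f$. The range of $Q^\circ$ consists exactly of those $f$ for which $\mu_f$ vanishes on polar sets. This description does not single out the sites $0$ and $1$, so $Q^\circ$ is *covariant*: its matrix entries are measurable in $\omega$, and
$$\langle Q^\circ_{T\omega}\delta_i,\delta_j\rangle=\langle Q^\circ_\omega\delta_{i+1},\delta_{j+1}\rangle .$$

**Example 1.** For the Fibonacci Hamiltonian the spectral measures are absolutely continuous with respect to a Hausdorff measure of positive dimension [D-K-L]. Thus $Q^\circ=1$, although the spectrum is singular. The potential is deterministic.

**Example 2.** If $\omega_0$ takes finitely many values, the entropy of $\mathbb P$ is the conditional entropy of $\omega_0$ given $\mathcal F_0$. So $\mathbb P$ is nondeterministic exactly when its entropy is positive. Such a process need not be mixing. Each coefficient may even be a function of all the others [O-W], and then no averaging over a local perturbation is available.

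Two classical facts will be used below.

**Theorem 1.**

1) ([S-T], Theorems I.6.8 and I.6.9.) *If probability measures $\lambda_n$ on a fixed compact interval converge weakly to $\lambda$, then*
$$\limsup_{n\to\infty}\int\log|E-x|\,d\lambda_n(x)\le\int\log|E-x|\,d\lambda(x)$$
*for every $E$, with equality outside a polar set.*

2) (Relative Fatou theorem [Do].) *If a finite positive measure $\alpha$ is absolutely continuous with respect to $\nu$, then for $\nu$-a.e. $E$*
$$\lim_{\eta\to0}\frac{K\alpha(E+i\eta)}{N(E+i\eta)}=\frac{d\alpha}{d\nu}(E).$$

The first lemma is the theorem of [S2] and [W-Z-Z] mentioned in the Introduction. We include its short proof.

**Lemma 2.** *Almost surely, all the measures $\mu_f^\circ$ are carried by $Z$.*

*Proof.* Let $u(n)$ be the Radon–Nikodym derivative of the measure $B\mapsto\langle\mathbf 1_B(J)\delta_0,\delta_n\rangle$ with respect to $\mu_{\delta_0}$. Then $\int|u(n)|^2d\mu_{\delta_0}\le1$. Hence, for $\mu_{\delta_0}$-a.e. $E$, the sequence $u$ solves $Ju=Eu$, with $u(0)=1$ and $u(n)=O(|n|)$. By Cramer's rule,
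$$D_{[-n,n]}(E)=a_0\cdots a_n\,D_{[-n,-1]}(E)\,u(n+1)+a_{-1}\cdots a_{-n-1}\,D_{[1,n]}(E)\,u(-n-1).$$

Apply $\limsup\frac1n\log|\cdot|$ to both sides, and use Theorem 1, the ergodic theorem and (2). Outside a polar set the left side gives $2L(E)+2A$. The right side gives at most $L(E)+2A$. So $L=0$ almost everywhere with respect to $\mu^\circ_{\delta_0}$. The same holds for $\delta_1$, and hence for every $f$. ▲

The next lemma says that, when $L(z)$ is small, the value $m_0(z)$ tells little about the next few coefficients. It is our form of Ledrappier's inequality. Let $\mathcal G_z$ be the $\sigma$-algebra generated by $\mathcal F_0$ and the random variable $m_0(z)$.

**Lemma 3.** *Let $z\in\mathbb C_+$ and $n\ge1$. Let $\xi$ be $\mathcal F_n$-measurable, with $0\le\xi\le1$. Then for every $\mathcal G_z$-measurable $Y\in L^2(\mathbb P)$,*
$$\big|\mathbb E\big[(\xi-\bar\xi)\,Y\big]\big|\le\sqrt{2nL(z)}\ \|Y\|_2 .\tag{6}$$

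*Proof.* We first add a small noise, so that the Weyl function has a density. Let $0<\varepsilon<\eta=\operatorname{Im}z$. Let $\zeta_j$, $j\in\mathbb Z$, be uniformly distributed in the unit disk and independent of each other and of $\omega$. Regard $\zeta$ as a diagonal operator and put
$$w_j=\langle(J_{[j,\infty)}-z-\varepsilon\zeta)^{-1}\delta_j,\delta_j\rangle .$$
Then $|w_j|\le(\eta-\varepsilon)^{-1}$, and $w_j\to m_j(z)$ uniformly as $\varepsilon\to0$. Moreover,
$$1/w_0=b_0-z-a_0^2w_1-\varepsilon\zeta_0 .\tag{7}$$
In particular, $|w_0|$ is bounded away from zero. Therefore
$$L_\varepsilon=-\mathbb E\log|a_0w_0|\to L(z)\qquad(\varepsilon\to0).$$

The variable $\zeta_0$ is independent of $(\omega,w_1)$. So, by (7), the conditional law of $w_0$ given $\mathcal F_k$ has a bounded density $p_k$ with respect to area, with bounded support. The conditional differential entropies
$$h_k=h(w_0|\mathcal F_k)=-\mathbb E\log p_k(w_0),\qquad k\ge0,$$
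are thus finite.

Let $k\ge1$, so that $a_0$ and $b_0$ are $\mathcal F_k$-measurable. The Jacobian of the map $1/w\mapsto w$ is $|w|^4$. Adding an independent summand does not decrease differential entropy. Hence (7) gives
$$h_k=h(1/w_0|\mathcal F_k)+4\,\mathbb E\log|w_0|\ \ge\ h(a_0^2w_1|\mathcal F_k)+4\,\mathbb E\log|w_0|=h(w_1|\mathcal F_k)-4L_\varepsilon .$$
By stationarity, $h(w_1|\mathcal F_k)=h_{k-1}$. Summing over $k$, we obtain
$$\mathbb E\log\frac{p_n(w_0)}{p_0(w_0)}=h_0-h_n\le4nL_\varepsilon .$$

By Bayes' formula, the law of $(\omega_0,\dots,\omega_{n-1})$ given $\mathcal F_0$ and $w_0$ has density $p_n(w_0)/p_0(w_0)$ with respect to its law given $\mathcal F_0$. Pinsker's inequality now yields
$$\mathbb E\,\big|\mathbb E[\xi\,|\,\mathcal F_0,w_0]-\bar\xi\,\big|^2\le\tfrac12(h_0-h_n)\le2nL_\varepsilon .$$

Let $F(\omega,w)$ be bounded, $\mathcal F_0$-measurable in $\omega$ and continuous in $w$. By the Cauchy–Schwarz inequality,
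$$\big|\mathbb E[(\xi-\bar\xi)F(\omega,w_0)]\big|\le\sqrt{2nL_\varepsilon}\ \|F(\omega,w_0)\|_2 .$$
Letting $\varepsilon\to0$ gives (6) for $Y=F(\omega,m_0(z))$. Such functions are dense in $L^2(\mathcal G_z)$. ▲

Logarithmic capacity enters through the last lemma of this section.

**Lemma 4.** *Let $\lambda$ be a random finite positive measure on a fixed compact interval, with $\mathbb E\int U\lambda\,d\lambda<\infty$. Then for $\nu$-a.e. $E\in Z$,*
$$\liminf_{\eta\to0}\ \frac{L(z)\ \mathbb E\big[K\lambda(z)^2\big]}{N(z)^2}=0,\qquad z=E+i\eta .\tag{8}$$

*Proof.* Fix $\eta$ and divide $\mathbb R$ into intervals $\Delta$ of length $\eta$. For $E\in\Delta$ we have $N(E+i\eta)\ge\nu(\Delta)/2$. So the measure $d\nu(E)/N(E+i\eta)$ gives each $\Delta$ mass at most $2$. On each $\Delta$, the function $K_\eta(x-\cdot)$ varies by a factor of at most $3$. Therefore
$$\int K_\eta(x-E)K_\eta(y-E)\,\frac{d\nu(E)}{N(E+i\eta)}\le\frac{18}\eta\int K_\eta(x-E)K_\eta(y-E)\,dE\le36\pi\,K_\eta(x-y).$$
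Integrate against $d\lambda(x)\,d\lambda(y)\,d\eta/\eta$ and take expectations. By (3),
$$\int\!\int_0^1\frac{\mathbb E[K\lambda(z)^2]}{N(z)}\,\frac{d\eta}\eta\,d\nu(E)\le36\pi\ \mathbb E\!\int U\lambda\,d\lambda<\infty .$$
Thus the inner integral is finite for $\nu$-a.e. $E$.

If $E\in Z$, then $L(E+i\eta)$ is positive and decreases to $0$ as $\eta\downarrow0$. By (4),
$$\int_0^1\frac{N(z)}{L(z)}\,\frac{d\eta}\eta=\int_0^1\frac{\partial}{\partial\eta}\log L(E+i\eta)\,d\eta=\infty .$$
The expression in (8) is the ratio of the integrand in the convergent integral to the integrand in the divergent one. So its lower limit is zero. ▲

## 2. Spectral measures of nondeterministic operators

Recall the classical result.

**Theorem 5 [K], [S1], [M].** *If $\mathbb P$ is nondeterministic, then $J$ almost surely has no absolutely continuous spectrum.*

Our main result replaces Lebesgue measure by capacity.

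**Theorem 6.** *If $\mathbb P$ is nondeterministic, then for almost every $\omega$ there is a Borel set $S_\omega\subset\mathbb R$ of zero logarithmic capacity such that*
$$\mathbf 1_{S_\omega}(J_\omega)=1 .$$
*In particular, all spectral measures of $J_\omega$ are carried by a set of Hausdorff dimension zero.*

Theorem 5 is not used in the proof. The first step is valid for every ergodic $\mathbb P$.

**Theorem 7.** *Let $f$ be a finitely supported vector with support in $(-\infty,-1]$. Then the random measure $\mu_f^\circ$ is $\mathcal F_0$-measurable.*

*Proof.* Fix $M>0$ and let $\lambda$ be the restriction of $\mu_f$ to $\{U\mu_f\le M\}$. Its energy is at most $M\|f\|^2$, so Lemma 4 applies to it. By Lemma 2, $\lambda$ is carried by $Z$. We will show that
$$\bar\lambda\le\mu_f\quad\text{almost surely.}\tag{9}$$

For $z=E+i\eta$ put
$$X=K\lambda(z),\qquad Y=K\mu_f(z)=\eta\operatorname{Im}\langle(J-z)^{-1}f,f\rangle .$$
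Then $0\le X\le Y$. By the Schur complement formula, the compression of $(J-z)^{-1}$ to $\ell^2((-\infty,-1])$ equals
$$\Big(J_{(-\infty,-1]}-a_{-1}^2m_0(z)\,\langle\cdot,\delta_{-1}\rangle\delta_{-1}-z\Big)^{-1}.$$
Thus the future acts on the past as a rank one perturbation with coupling $-a_{-1}^2m_0(z)$, and $Y$ is $\mathcal G_z$-measurable. Consequently, $\tilde X=\mathbb E[X|\mathcal G_z]$ satisfies
$$0\le\tilde X\le Y,\qquad\|\tilde X\|_2\le\|X\|_2 .$$

Let $\xi$ be $\mathcal F_n$-measurable, with $0\le\xi\le1$. Applying Lemma 3 to $\tilde X$, we get
$$\mathbb E[\bar\xi X]=\mathbb E[\bar\xi\tilde X]\le\mathbb E[\xi\tilde X]+\sqrt{2nL(z)}\,\|X\|_2\le\mathbb E[\xi Y]+\sqrt{2nL(z)}\,\|X\|_2 .\tag{10}$$

Consider the non-random measures $\alpha=\mathbb E[\bar\xi\lambda]$ and $\beta=\mathbb E[\xi\mu_f]$. Both are bounded by a multiple of $\nu$, because $\mu_f$ is bounded by a multiple of $\sum_{j\in\operatorname{supp}f}\mu_{\delta_j}$. Dividing (10) by $N(z)$ gives
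$$\frac{K\alpha(z)}{N(z)}\le\frac{K\beta(z)}{N(z)}+\left(\frac{2n\,L(z)\,\mathbb E[K\lambda(z)^2]}{N(z)^2}\right)^{1/2}.$$
For $\nu$-a.e. $E\in Z$, let $\eta\to0$ along a sequence supplied by Lemma 4. By part 2) of Theorem 1,
$$\frac{d\alpha}{d\nu}\le\frac{d\beta}{d\nu}\qquad\nu\text{-a.e. on }Z .$$
Since $\alpha$ is carried by $Z$, it follows that $\alpha\le\beta$.

Now $\alpha=\mathbb E[\xi\bar\lambda]$. So for every continuous $\varphi\ge0$,
$$\mathbb E\Big[\xi\Big(\int\varphi\,d\mu_f-\int\varphi\,d\bar\lambda\Big)\Big]\ge0 .$$
Here $\xi$ can be the indicator of any set in $\bigcup_n\mathcal F_n$, and this algebra generates the Borel sets of $\Omega$. Hence the expression in parentheses is almost surely non-negative. Taking a countable dense family of functions $\varphi$ gives (9).

The measure $\bar\lambda$ is an average of measures that vanish on polar sets, so it vanishes on polar sets as well. Thus (9) improves to $\bar\lambda\le\mu_f^\circ$. Letting $M\to\infty$ through the integers, we obtain
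$$\overline{\mu_f^\circ}\le\mu_f^\circ\quad\text{almost surely.}$$
The two sides have the same expected total mass. They are therefore almost surely equal, and the left side is $\mathcal F_0$-measurable. ▲

The second step applies to any covariant projection, however small its trace.

**Lemma 8.** *Let $Q=Q_\omega$ be a covariant family of orthogonal projections commuting with $J_\omega$, and let $Q\neq0$ with positive probability. Suppose that $\mu_{Qf}$ is $\mathcal F_0$-measurable for every finitely supported $f$ with support in $(-\infty,-1]$. Then $\mathbb P$ is deterministic.*

*Proof.* By covariance, $q=\mathbb E\|Q\delta_0\|^2>0$. Put $\Pi=1-Q$ and
$$M_n=\overline{\operatorname{span}}\,\{\Pi\delta_j:\ j<n\}.$$
We first prove that
$$\Pi\delta_0\in M_0\quad\text{almost surely.}\tag{11}$$

Since $\Pi$ commutes with $J$, we have $JM_n\subset M_{n+1}$. If $\Pi\delta_n\in M_n$, then
$$a_n\Pi\delta_{n+1}=J\Pi\delta_n-b_n\Pi\delta_n-a_{n-1}\Pi\delta_{n-1}\in M_{n+1}.$$
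So the event $\{\Pi\delta_0\in M_0\}$ is contained in its shift $\{\Pi\delta_1\in M_1\}$. By ergodicity, its probability is $0$ or $1$.

Suppose that it is $0$. Then almost surely, for every $n$, the component of $\Pi\delta_n$ orthogonal to $M_n$ is non-zero. Let $g_n$ be this component, normalized. The vectors $g_n$ are orthonormal and lie in the range of $\Pi$. They are measurable in $\omega$, being limits of finite Gram–Schmidt constructions, and they are covariant. Stationarity and Bessel's inequality give
$$1=\mathbb E\sum_n|\langle g_0,\delta_{-n}\rangle|^2=\mathbb E\sum_n|\langle g_n,\delta_0\rangle|^2\le\mathbb E\|\Pi\delta_0\|^2=1-q .$$
This contradiction proves (11).

By the hypothesis and polarization, the numbers
$$\langle J^kQ\delta_i,\delta_j\rangle,\qquad k\ge0,\tag{12}$$
are $\mathcal F_0$-measurable for $i,j\le-1$. The identity
$$a_{-1}\delta_0=(J-b_{-1})\delta_{-1}-a_{-2}\delta_{-2}$$
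extends this to $i,j\le0$. In particular, the Gram matrix of the vectors $\Pi\delta_j$, $j\le0$, is $\mathcal F_0$-measurable.

Enumerate the finitely supported vectors with complex rational entries and support in $(-\infty,-1]$. Let $u_l$ be the first of them with $\|\Pi u_l-\Pi\delta_0\|<1/l$. It exists by (11), and it is $\mathcal F_0$-measurable. For $k=1,2$,
$$\begin{aligned}
\langle J^k\delta_0,\delta_0\rangle&=\langle J^kQ\delta_0,\delta_0\rangle+\lim_{l\to\infty}\langle J^k\Pi u_l,\Pi u_l\rangle\\
&=\langle J^kQ\delta_0,\delta_0\rangle+\lim_{l\to\infty}\Big(\langle J^ku_l,u_l\rangle-\langle J^kQu_l,u_l\rangle\Big).
\end{aligned}$$

The terms containing $Q$ are $\mathcal F_0$-measurable by (12). The vector $Ju_l$ involves only the coefficients $a_j,b_j$ with $j\le-1$. So $\langle Ju_l,u_l\rangle$ and $\langle J^2u_l,u_l\rangle=\|Ju_l\|^2$ are $\mathcal F_0$-measurable too. We conclude that
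$$\langle J\delta_0,\delta_0\rangle=b_0\qquad\text{and}\qquad\langle J^2\delta_0,\delta_0\rangle=a_{-1}^2+b_0^2+a_0^2$$
are $\mathcal F_0$-measurable. Hence so is $\omega_0=(a_0,b_0)$. ▲

*Proof of Theorem 6.* The projection $Q^\circ$ defined in (5) is covariant and commutes with $J$. By Theorem 7, the measures $\mu_{Q^\circ f}=\mu_f^\circ$ are $\mathcal F_0$-measurable for all finitely supported $f$ with support in $(-\infty,-1]$. Since $\mathbb P$ is nondeterministic, Lemma 8 forces $Q^\circ=0$ almost surely. The polar set $S_\omega=\{U\rho=\infty\}$ then has the required property. ▲

We finish with three consequences.

**Corollary 9.**

1) *A finitely valued ergodic potential of positive entropy almost surely has spectral measures of Hausdorff dimension zero.*

2) *Let $\Omega'\subset\Omega$ be a subshift over a finite alphabet. Suppose that each $J_\omega$, $\omega\in\Omega'$, has a spectral measure that is not carried by a polar set. Then $\Omega'$ has zero topological entropy.*

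3) *If $\mathbb P$ is nondeterministic, then the spectral measures are almost surely singular with respect to the density of states. The spectral measures of two independent samples are almost surely mutually singular.*

*Proof.* Statement 1) follows from Theorem 6 and Example 2. In 2), every ergodic measure on $\Omega'$ is deterministic by Theorem 6, and so has entropy zero. The variational principle gives the claim.

For 3), the inequality $L\ge0$ in (2) shows that $\nu$ has finite energy. Hence $\nu(S_\omega)=0$. If $\omega'$ is independent of $\omega$, the conditional expectation of $\rho_{\omega'}(S_\omega)$ given $\omega$ is $2\nu(S_\omega)=0$. ▲
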